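\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\calclayout
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sp}{Sp}

\title[Motives attached to Calabi-Yau operators]{Motives in characteristic $p$\\ attached to Calabi-Yau operators}
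\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Calabi-Yau operators are defined by integrality properties of their solutions at one point of maximal unipotent monodromy. All of them are conjectured to come from geometry, but outside the rigid case this has only been verified example by example. To every Calabi-Yau operator $L$ and almost every prime $p$ we attach a pure overconvergent $F$-isocrystal of weight three that occurs in the cohomology of a smooth projective family in characteristic $p$. It is congruent to $L$, and its Frobenius eigenvalues are the numbers that Dwork's unit-root method extracts from the solutions of $L$. These numbers therefore satisfy the Riemann hypothesis. Under an inequality on the exponents, which allows any number of singular points and accessory parameters, the isocrystal is $L$ itself. In characteristic zero we deduce that such operators are determined by their Riemann symbols.
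\end{abstract}

\maketitle

\section{Introduction}

The Picard-Fuchs operator of the mirror quintic, studied by Candelas, de la Ossa, Green and Parkes \cite{COGP}, has three striking arithmetic properties: its holomorphic solution, its mirror map and its instanton numbers are integral. Almkvist and Zudilin \cite{AZ} turned these properties into a definition, and more than 500 \emph{Calabi-Yau operators} have since been collected, many of them by computer search \cite{AESZ,vS}. The definition mentions no algebraic variety. The central conjecture of the subject, a sharpened special case of the Bombieri-Dwork conjecture \cite{And}, is that a family of varieties is nevertheless always present.

General results in this direction have relied on rigidity. Katz \cite{Ka} showed that rigid local systems are of geometric origin. Bogner and Reiter \cite{BR} treated the symplectically rigid ones of rank four, and F{\ae}rgeman \cite{Fae} treated arbitrary reductive groups. Esnault and Groechenig \cite{EG} constructed Frobenius structures on rigid connections. Doran and Malmendier \cite{DM} gave an iterative construction of Calabi-Yau families which accounts for the 60 symplectically rigid Calabi-Yau operators and for 30 non-rigid ones. Most Calabi-Yau operators are not rigid, however. For these one has had to find a suitable family in each case, and for some none is known; see \cite{Rei}.

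The link between geometry and integrality is $p$-adic. A Picard-Fuchs operator carries a Frobenius structure for almost every prime. From such a structure Kontsevich, Schwarz and Vologodsky \cite{KSV,Vol}, Beukers and Vlasenko \cite{BV}, and Vargas-Montoya \cite{VM} derived integrality theorems. Assuming geometric origin, Samol and van Straten \cite{SvS} and Candelas, de la Ossa and van Straten \cite{COS} computed Euler factors from the differential equation alone, following Dwork \cite{Dw}. The existence of Frobenius structures for the experimentally found operators is conjectured in \cite{Vla}; see also \cite{VM}.

This paper goes in the opposite direction, from integrality to geometry. We show that the conditions at a single point produce, for almost every $p$, a global Frobenius structure and a family of varieties over $\F_p$. No rigidity is assumed.

\section{Summary of results}

Put $\theta=t\,d/dt$. We call a monic operator $L\in\Q(t)[\theta]$ of order $n\ge2$ \emph{admissible} if it has the following properties.
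\begin{itemize}
\item It is irreducible over $\mathbb{C}(t)$ and Fuchsian with rational exponents.
\item It reduces to $\theta^n$ at $t=0$.
\item It is self-dual: up to sign it is conjugate to its adjoint by some $h\in\Q(t)^\times$.
\end{itemize}
Let $y_j=y_0(\log t)^j/j!+\cdots$, with $y_0(0)=1$, be the Frobenius basis of solutions at $0$, and put $q=\exp(y_1/y_0)$. For $n=4$ the instanton numbers $n_d$ are defined by
\[
 K=\Big(q\frac{d}{dq}\Big)^2\,\frac{y_2}{y_0}=1+\sum_{d\ge1}n_d\,d^3\frac{q^d}{1-q^d}.
\]

\begin{definition}\label{def:CY}
A Calabi-Yau operator is an admissible operator of order four such that $y_0$, $q$ and all $n_d$ are $p$-integral for all but finitely many primes $p$.
\end{definition}

These are the conditions of \cite{AZ,vS}, with integrality required only in its weakest form. The shorter definition recalled in \cite{DM} lists only the condition on $y_0$; we use all three. Some authors allow $h$ to be algebraic. That case reduces to ours on multiplying the solutions by a radical of a rational function, which changes neither $q$ nor the $n_d$.

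Let $\Sigma$ be the set of singular points of $L$ together with $\infty$, let $U=\PP^1\setminus\Sigma$, and let $M$ be the connection on $U$ defined by $L$. An $F$-isocrystal on a curve over $\F_p$ is \emph{of geometric origin} if, over a dense open set $V$ and after extending coefficients, it is a subquotient of a Tate twist of the relative crystalline cohomology of a smooth projective morphism $Y\to V$.

\begin{theorem}\label{thm:A}
Let $L$ be a Calabi-Yau operator. For almost all $p$ there are a connection $M_\infty$ on $U$ over $\Z_p$ and an \'etale cover $U'\to U$ of degree at most two with the following properties.
\begin{enumerate}
\item $M_\infty$ and $M$ are isomorphic over $\Z_p[[t]]$, and they are isomorphic modulo $p$ on all of $U$. If the differential Galois group of $L$ is $\Sp_4$, they are isomorphic modulo $p^3$.
\item On $U'_{\F_p}$, the connection $M_\infty$ underlies an absolutely irreducible overconvergent $F$-isocrystal $\cE_p$. It is pure of weight three and of geometric origin.
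\item Put $\varpi_1=y_0$ and $\varpi_2=y_0\theta y_1-y_1\theta y_0$. The series $R_j=\varpi_j(t)/\varpi_j(t^p)$ continue analytically over the ordinary locus of $\cE_p$, which omits finitely many points. Let $x$ be an ordinary point with residue field $\F_Q$, and let $r_j\in\Z_p^\times$ be the norm of the value of $R_j$ at the Teichm\"uller lift of $x$. Then the Frobenius eigenvalues of $\cE_p$ at $x$ are
\[
 r_1,\qquad Q\,r_2/r_1,\qquad Q^2r_1/r_2,\qquad Q^3/r_1 .
\]
In particular these four $p$-adic numbers are algebraic, and all their complex conjugates have absolute value $Q^{3/2}$.
\end{enumerate}
If the exponents of $L$ at the finite singular points are integers, then $U'=U$.
\end{theorem}

The four numbers in (3) are the ones computed in \cite{SvS}. The next theorem gives a condition under which no correction of $M$ is needed. Write $\lambda_s$ for the smallest exponent of $L$ at $s$, and consider the inequality
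\begin{equation}\label{eq:small}
 \sum_{s\in\Sigma}\lceil 2\lambda_s\rceil\le 1 .
\end{equation}
It holds, for example, if $\lambda_s=0$ at all finite points and $\lambda_\infty\le\frac12$, whatever the number of conifold points and apparent singularities. The 14 hypergeometric operators and all 33 non-rigid operators listed in \cite[Section~10]{DM} are of this kind.

\begin{theorem}\label{thm:B}
Let $L$ be a Calabi-Yau operator with differential Galois group $\Sp_4$ that satisfies \eqref{eq:small}. Then Theorem~\ref{thm:A} holds with $M_\infty=M$. Thus, for almost all $p$, the operator $L$ itself has a strong Frobenius structure on $U'$, and it is a factor of the crystalline Gauss-Manin connection of a smooth projective family in characteristic $p$. At $t=0$ the Frobenius matrix is
\[
 (1+b_p\Res^3)\operatorname{diag}(1,p,p^2,p^3),\qquad b_p\in\Z_p,
\]
in the basis \eqref{eq:basis}, where $\Res$ is the residue of the connection.
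\end{theorem}

Apart from the value of $b_p$, this is the form of the matrix predicted in \cite{COS}. Letting $p$ vary, we obtain two statements in characteristic zero.

\begin{theorem}\label{thm:C}
Let $L$ be a Calabi-Yau operator with differential Galois group $\Sp_4$.
\begin{enumerate}
\item At every point, the sizes of the Jordan blocks of the local monodromy are the multiplicities of the exponents. In particular, no logarithms occur at a point with distinct exponents, even if these differ by integers.
\item If \eqref{eq:small} holds, then no other Calabi-Yau operator with group $\Sp_4$ has the same Riemann symbol as $L$.
\end{enumerate}
\end{theorem}

So integrality determines all accessory parameters, and in this respect it replaces rigidity. We do not construct a family of varieties in characteristic zero; that part of the conjecture remains open.

The paper is organized as follows. In Section~\ref{sec:formal} we translate integrality into a Frobenius structure over $\Z_p[[t]]$. A priori this formal matrix has no analytic continuation. In Section~\ref{sec:tower} we use it to build an infinite tower of Frobenius antecedents of $M$ on a complete curve. Section~\ref{sec:conv} contains the main new step: the formal matrix is approximated by rational matrices with poles, and each stage of the tower makes the polar parts $p$-adically smaller. The tower therefore converges to a fixed point of Frobenius. The three theorems are proved in Sections~\ref{sec:A}, \ref{sec:B} and~\ref{sec:C}. We work in arbitrary order $n$ wherever this costs nothing.

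\section{Calabi-Yau operators and formal Frobenius structures}\label{sec:formal}

\subsection{Self-dual operators}
Let $L$ be admissible of order $n$, and put $w=n-1$. The differential module $M=\Q(t)[\theta]/\Q(t)[\theta]L$ has a cyclic vector $\omega$, the class of $1$. Let $\Fil^i$ be the span of $\omega,\nabla_\theta\omega,\dots,\nabla_\theta^{w-i}\omega$. Self-duality provides a nondegenerate horizontal $(-1)^w$-symmetric pairing on $M$ with $(\Fil^i)^\perp=\Fil^{n-i}$; see \cite{Bog}. For large $p$ put
\[
 \widehat M=\bigoplus_{a=0}^w\Z_p[[t]]\,\nabla_\theta^a\omega,\qquad
 \widehat N=\sum_{i=0}^w p^{-i}\Fil^i\widehat M .
\]
The pairing $\langle\,,\rangle$ is perfect on $\widehat M$, and $p^w\langle\,,\rangle$ is perfect on $\widehat N$.

\begin{definition}
Let $\sigma(t)=t^p$. A formal Frobenius structure for $L$ at $p$ is a horizontal isomorphism $\varphi:\sigma^*\widehat N\to\widehat M$ that respects these perfect pairings.
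\end{definition}

By Taylor's formula \eqref{eq:taylor} below, one may equally use any lift of Frobenius with $\sigma(t)\in t^p(1+p\Z_p[[t]])$.

\subsection{Instanton numbers}
The following formulas are essentially those of \cite{KSV,SV}.

\begin{proposition}\label{prop:formal}
A Calabi-Yau operator has a formal Frobenius structure at almost every prime.
\end{proposition}

\begin{proof}
Put $\vartheta=q\,d/dq$. Up to a left factor, $L$ equals $\vartheta^2K^{-1}\vartheta^2y_0^{-1}$; see \cite{AZ}. Since $y_0$, $q/t$ and $K$ are units of $\Z_p[[t]]$, the module $\widehat M$ has a basis $e_i\in\Fil^i$ with
\begin{equation}\label{eq:basis}
 e_3=\omega/y_0,\quad \nabla_\vartheta e_3=e_2,\quad \nabla_\vartheta e_2=Ke_1,\quad
 \nabla_\vartheta e_1=e_0,\quad \nabla_\vartheta e_0=0 .
\end{equation}
Up to a constant, the pairing is given by $\langle e_3,e_0\rangle=\langle e_1,e_2\rangle=1$ and $\langle e_i,e_j\rangle=0$ for $i+j\ne3$. Take $\sigma(q)=q^p$. The basis $f_i=\sigma^*(p^{-i}e_i)$ of $\sigma^*\widehat N$ satisfies the same differential equations, with $K(q^p)$ in place of $K(q)$. The series
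\[
 \Psi=\sum_{d\ge1}n_d\sum_{p\nmid m}\frac{q^{dm}}{m^3}\in\Z_p[[q]]
\]
satisfies $\vartheta^3\Psi=K(q)-K(q^p)$. It follows that
\[
 f_0\mapsto e_0,\quad f_1\mapsto e_1,\quad
 f_2\mapsto e_2-(\vartheta^2\Psi) e_1+(\vartheta\Psi) e_0,\quad
 f_3\mapsto e_3-(\vartheta\Psi) e_1+2\Psi e_0
\]
is a horizontal isometry.
\end{proof}

In orders two and three the normal form is $\vartheta^ny_0^{-1}$. There the integrality of $y_0$ and $q$ suffices, with $f_i\mapsto e_i$.

\section{The antecedent construction}\label{sec:tower}

From now on $L$ is admissible of order $n=w+1$, and $p$ is a large prime at which $L$ has a formal Frobenius structure $\varphi$. A quantity is called \emph{bounded} if it has a bound depending only on $L$. Finitely many such bounds occur, and we take $p$ larger than all of them.

\subsection{Integral models}
Let $\nu$ be an even common denominator of the exponents. Let $X$ be the smooth projective curve with function field
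\[
 E\big(t,\ (t-s)^{1/\nu}: s\in\Sigma\setminus\{0,\infty\}\big).
\]
Here $E$ is a Galois number field containing the finite points of $\Sigma$ and the $\nu$th roots of unity, over which the points above $t=0$ are rational. The cover $X\to\PP^1_\Q$ is Galois, and it is \'etale over $U\cup\{0\}$. Let $D$ be the reduced preimage of $\Sigma$.

On $X$ the local monodromies are unipotent. We write $M$ also for Deligne's extension to $X$, which has logarithmic poles on $D$ and nilpotent residues. The pairing extends to a perfect one, and the $\Fil^i$ extend to subbundles. The connection remains absolutely irreducible on $X$: it is semisimple, and the monodromy above $0$ is a single Jordan block.

Let $\g\subset\End M$ be the bundle of skew-adjoint endomorphisms, with the induced filtration. Let $\rho$ be the largest integer such that $\Fil^{1-\rho}\g$ contains no nonzero $\nabla$-stable subbundle.

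\begin{lemma}\label{lem:rho}
One has $\rho\ge1$. If $n$ is even and the differential Galois group is $\Sp_n$, then $\rho=w$.
\end{lemma}

\begin{proof}
The fibre above $0$ of a nonzero stable subbundle contains a nonzero element commuting with $\Res$. This element is a polynomial in $\Res$. If it lies in $\Fil^0$ it is a scalar, and so it is not skew-adjoint. In the second case $\g$ is irreducible and $\Fil^{1-w}\g\ne\Fil^{-w}\g=\g$.
\end{proof}

Spread these data out, choose a prime of $E$ above $p$, and let $W$ be the completed local ring there. We now regard $(X,D)$ and $M$ as smooth objects over $W$. The decomposition group $G$ has order prime to $p$. It acts on $X$ and $M$, and $X/G=\PP^1_{\Z_p}$. A bar denotes reduction modulo $p$. Fix $x_0\in\bar X$ above $t=0$. A hat now denotes completion at $x_0$, where the completed local ring is $W[[t]]$.

\begin{lemma}\label{lem:model}
There is a bounded $c$ with the following properties.
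\begin{enumerate}
\item Every line subbundle of $\bar M$ has degree at most $c$.
\item Every $\nabla$-stable subsheaf of $\bar M$ of rank strictly between $0$ and $n$ has negative degree, also after extension of the residue field.
\item Let $\xi$ be a rational section of $\bar\g$ such that $\nabla\xi$ is regular at $x$, as a logarithmic form. If the image of $\xi$ in $\bar\g/\Fil^{1-\rho}$ has a pole of order at most $m$ at $x$, then $\xi$ has a pole of order at most $m+c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), embed $M$ as a subbundle in a sum of line bundles and spread out. The stable subsheaves of nonnegative degree and intermediate rank are parametrized by closed subschemes of finitely many relative Quot schemes. These have empty generic fibre, which gives (2).

For (3), apply at most $n^2$ logarithmic derivations to the sections of $(\g/\Fil^{1-\rho})^\vee\subset\g^\vee$. By the definition of $\rho$, the results generate a subsheaf of finite colength, and the colength is the same modulo almost every prime. By the Leibniz rule, the sections of this subsheaf pair with $\xi$ to give poles of order at most $m+n^2$.
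\end{proof}

\subsection{Frobenius pullback}
By a \emph{connection} we mean a vector bundle with a logarithmic connection. A \emph{$p$-lattice} is a vector bundle $N$ with a logarithmic connection on $N[1/p]$ such that $p\nabla$ preserves $N$ and induces a nilpotent linear map on $\bar N$. Every connection is a $p$-lattice. All ranks will be at most $n^2<p-1$.

Cover the $p$-adic completion of $X$ by affine charts $\operatorname{Spf}A$, each with an \'etale coordinate $z$ such that $dz/z$ generates $\Omega^1(\log D)$. Put $\partial=z\,d/dz$, and let $\sigma$ be the lift of the absolute Frobenius with $\sigma(z)=z^p$. For a $p$-lattice $N$, the module $\sigma^*N$ is a connection, because $\nabla_\partial(1\otimes y)=1\otimes p\nabla_\partial y$. If $\sigma'$ is another lift, with $\sigma'(z)=\sigma(z)\exp(pg)$, then Taylor's formula
\begin{equation}\label{eq:taylor}
 \sigma'^*N\longrightarrow\sigma^*N,\qquad
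 1\otimes y\longmapsto\sum_{j\ge0}\frac{g^j}{j!}\otimes(p\nabla_\partial)^jy
\end{equation}
converges to a horizontal isomorphism. Indeed, $(p\nabla_\partial)^j$ is divisible by $p^{\lfloor j/n^2\rfloor}$, while $\ord_p j!\le(j-1)/(p-1)$. These isomorphisms glue the $\sigma^*N$ to a connection $F^*N$, as in \cite{Fal}. It is algebraic by Grothendieck's existence theorem. The functor $F^*$ commutes with tensor products, duals and the action of $G$.

Let $N_\eta$ be the $p$-adic completion of the stalk of $N$ at the generic point of $\bar X$. For $y\in N_\eta$ and a closed point $x\in\bar X$, put
\[
 v_x(y;N)=\sup\{m: y\in N_x+p^mN_\eta\}.
\]
This is the $p$-adic valuation of the polar part of $y$ at $x$. If $v_x(y;N)\ge m$ for all $x$, then $y$ defines a global section of $N/p^m$. We shall often use that $N_\eta\cap N_x[1/p]=N_x$.

The next lemma is a form of the Frobenius antecedent of Christol \cite{Chr} and of the lifted Cartier transform \cite{OV,Shi,Xu}. We include the short proof.

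\begin{lemma}\label{lem:ante}
The following statements hold on $X$ and over $W[[t]]$, and (1) also holds at $\eta$.
\begin{enumerate}
\item For a $p$-lattice $N$, the map $y\mapsto F^*y=1\otimes y$ is a bijection from the sections of $N/p^r$ killed by $p\nabla$ onto the horizontal sections of $F^*N/p^r$. It is independent of $\sigma$ and preserves $\min(v_x,r)$.
\item A connection $P$ whose reduction has nilpotent $p$-curvature and nilpotent residues is of the form $F^*N$. The $p$-lattice $N$ is unique up to unique isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a chart, $\sigma^*N=\bigoplus_{i=0}^{p-1}z^i\otimes N$. The operator $\nabla_\partial$ acts on the $i$th summand as $i+p\nabla_\partial$, which is invertible for $i\ne0$. This gives the bijection and the claim about $v_x$. Independence of $\sigma$ follows from \eqref{eq:taylor}, since $(p\nabla_\partial)^{j-1}/j!$ is integral for $j\ge1$.

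(2) On a chart, $\nabla_\partial^p-\nabla_\partial$ is topologically nilpotent. Hence $P=\bigoplus_{i=0}^{p-1}P_i$, where $\nabla_\partial-i$ is topologically nilpotent on $P_i$. The $P_i$ are $\sigma(A)$-modules. For $0<i<p$, multiplication by $z$ maps $P_{i-1}$ injectively into $P_i$. It is onto, because the residue on $P/zP$ is topologically nilpotent. Thus $P=A\otimes_{\sigma(A)}P_0$. We take $N=P_0$, with $A$ acting through $\sigma$ and with the given $\nabla_\partial$ in the role of $p\nabla_\partial$. Part (1), applied to $\Hom$, gives uniqueness, so the local solutions glue.
\end{proof}

\subsection{The tower}
Put
\[
 M_0=M,\qquad N_0=\sum_i p^{-i}\Fil^iM,\qquad M_{-1}=F^*N_0,\qquad \varphi_0=\varphi .
\]
The passage from $M_0$ to $M_{-1}$ is one step of the Higgs-de Rham flow of Lan, Sheng and Zuo \cite{LSZ}, which in rank two goes back to Mochizuki \cite{Moc}. We run this flow backwards. Sequences of antecedents also appear in \cite{Beu,VM}.

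\begin{proposition}\label{prop:tower}
For $k\ge0$ there are $G$-equivariant connections $M_k$ on $X$ with nilpotent residues, and $G$-equivariant $p$-lattices $N_k$, with the following properties.
\begin{enumerate}
\item $F^*N_k=M_{k-1}$, and
\[
 p^wN_k\subset M_k=\{y:\nabla_\partial^jy\in N_k\text{ for }0\le j\le w\}.
\]
\item $M_k$ has a perfect horizontal pairing. Its multiple by $p^w$ is perfect on $N_k$ and pulls back to the pairing on $M_{k-1}$.
\item There are horizontal isometries $\varphi_k:\widehat M_{k-1}\to\widehat M_k$. For $k\ge1$ they map $\widehat N_{k-1}$ onto $\widehat N_k$ and satisfy $F^*\varphi_k=\varphi_{k-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a $p$-lattice $N$ put $N^{(m)}=\{y:\nabla_\partial^jy\in N\text{ for }0\le j\le m\}$. Locally this is the kernel of the linear map $\nabla_\partial^m:N^{(m-1)}\to p^{-1}N/N$. Thus $N^{(m-1)}/N^{(m)}$ is locally free on $\bar X$, the sheaf $N^{(m)}$ is a vector bundle containing $p^mN$, and its formation commutes with completion. By induction on $m$, the module $\widehat N_0^{(m)}$ has the basis
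\[
 p^{-\max(i-m,0)}\,\nabla_\theta^{w-i}\omega\qquad(0\le i\le w).
\]
Hence $\widehat N_0^{(w+1)}=\widehat N_0^{(w)}=\widehat M_0$. Two vector bundles in $N_0[1/p]$ that agree at $\eta$ and in characteristic zero are equal, so $N_0^{(w)}=M_0$.

Suppose that $M_k$ and $\varphi_k$ have been constructed. Since $\widehat M_k\cong\sigma^*\widehat N_0$, the $p$-curvature of $\bar M_k$ is nilpotent. Lemma~\ref{lem:ante} gives $N_{k+1}$, with its pairing and $G$-action, and an isometry $\varphi_{k+1}:\widehat N_k\to\widehat N_{k+1}$. Put $M_{k+1}=N_{k+1}^{(w)}$. The locally free quotient $N_{k+1}^{(w)}/N_{k+1}^{(w+1)}$ vanishes at $x_0$, so it is zero, and $M_{k+1}$ is $\nabla$-stable. Its residues are nilpotent because those of $F^*N_{k+1}$ are. The rescaled pairing on $M_{k+1}$ is perfect in characteristic zero and at $x_0$. It is therefore perfect in codimension one, and hence everywhere.
\end{proof}

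We write $H_k=\Hom(M_{k-1},M_k)$ and $H_k'=\Hom(N_{k-1},N_k)$. For $k\ge1$,
\begin{equation}\label{eq:HH}
 F^*H_k'=H_{k-1},\qquad p^wH_k\subset H_k',\qquad p^wH_k'\subset H_k .
\end{equation}

\section{Convergence of the tower}\label{sec:conv}

\subsection{Rational approximations}
A \emph{similitude of precision $r$} is an element $u\in H_{k,\eta}$ such that
\[
 \nabla u\equiv0,\qquad u^*u\equiv f \pmod{p^r}
\]
for a unit $f\in\cO_\eta$, called the multiplier. Here $u^*$ is the adjoint. If $f=1$, we call $u$ an \emph{isometry of precision $r$}.

\begin{lemma}\label{lem:approx}
For every $r$ there is a $G$-invariant similitude $u\in H_{0,x_0}$ of precision $r$ with $u\equiv\varphi_0$ modulo $(p^r,t^r)$.
\end{lemma}

\begin{proof}
Using $\sigma(t)=t^p$, we may work over the local ring $R$ of $(\Z/p^r)[t]$ at $t=0$. It is finite and free over the corresponding local ring $R'$ of $(\Z/p^r)[t^{p^r}]$, and $\nabla_\theta$ is $R'$-linear. The completion of $R'$ is flat over $R'$. Hence the horizontal sections over $R$ are $t$-adically dense among those over $(\Z/p^r)[[t]]$. Choose such a section $u\equiv\varphi_0$ modulo $t^r$.

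The endomorphism $T=u^*u$ is horizontal and self-adjoint, and $T\equiv1$ modulo $t^r$. Its reduction commutes with the $p$-curvature of $\bar M_{-1}$, which is $-\sigma^*(p\nabla_\theta)$, a single nilpotent Jordan block. So $T/f$ is unipotent, where $f=\operatorname{tr}(T)/n$. Replace $u$ by $u\,(T/f)^{-1/2}$, defined by the finite binomial series.
\end{proof}

Let $u\in H_{k-1,\eta}$ be a similitude of precision $r>n$. By Lemma~\ref{lem:ante} there is $u'\in H'_{k,\eta}$, unique modulo $p^r$, with $p\nabla u'\equiv0$ and $F^*u'\equiv u$ modulo $p^r$. We call $u'$ the \emph{antecedent} of $u$. It satisfies
\begin{equation}\label{eq:vante}
 \min\big(r,v_x(u';H_k')\big)=\min\big(r,v_x(u;H_{k-1})\big).
\end{equation}
For $j\le w$ we have $\nabla_\partial^ju'\in H'_{k,\eta}$. So the Leibniz rule and Proposition~\ref{prop:tower}(1) give $u'\in H_{k,\eta}$. By \eqref{eq:HH}, $u'$ is a similitude of precision $r-n$. Its multiplier $f'$ satisfies $F^*f'\equiv f$ modulo $p^r$.

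\subsection{Regularity modulo $p$}
For a closed point $x$, let $z$ now lift a uniformizer of $\bar X$ at $x$, chosen as an equation of $D$ if $x\in D$. Again put $\partial=z\,d/dz$. Let $y$ be a nonzero rational section of a connection on $\bar X$ with nilpotent residues. Inspection of the leading term shows that
\begin{equation}\label{eq:divp}
 \ord_x\nabla_\partial y>\ord_xy\quad\Longrightarrow\quad p\mid\ord_xy .
\end{equation}
We shall play this divisibility against bounds that do not depend on $p$.

Multiplication by $p^w$ induces a map $\beta_k:\bar N_k\to\bar M_k$. It is the transpose of the map $\alpha_k:\bar M_k\to\bar N_k$ induced by inclusion. Both have generic rank one, as one sees at $x_0$. Let $\ell_k\subset\bar M_k$ and $\ell'_k\subset\bar N_k$ be the saturations of their images. Then $\ell_0=\Fil^w\bar M$, and $\alpha_k$ factors as
\begin{equation}\label{eq:alpha}
 \bar M_k\twoheadrightarrow\ell_k^{-1}\longrightarrow\ell_k'\hookrightarrow\bar N_k .
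\end{equation}

\begin{lemma}\label{lem:cyclic}
Suppose that $k=0$, or that $\bar M_{k-1}\cong\bar M$. At every $x$ there is $\mu\in p^wN_{k,x}$ such that $\bar\mu,\nabla_\partial\bar\mu,\dots,\nabla_\partial^w\bar\mu$ span a submodule of $\bar M_{k,x}$ of colength at most $c_1$. The number $c_1$ is bounded, independently of $k$.
\end{lemma}

\begin{proof}
Let $k\ge1$. The line $\ell_k'$ is killed by $p\nabla$, so its Frobenius pullback is a line subbundle of $\bar M_{k-1}$. Lemma~\ref{lem:model}(1) gives $p\deg\ell'_k\le c$, whence $\deg\ell_k'\le0$. By \eqref{eq:alpha}, $\deg\ell_k\ge0$, and $\beta_k$ has at most $\deg\ell_k$ zeros. For $k=0$ the degree of $\ell_0$ is fixed, and $\beta_0$ has no zeros.

The Wronskian of $\ell_k$ is a section of
\[
 \det\bar M_k\otimes\ell_k^{-n}\otimes\Omega^1(\log D)^{n(n-1)/2}
\]
that does not vanish at $x_0$. The pairing shows that $\deg\bar M_k=0$. Hence $\deg\ell_k$ is bounded above, and the numbers of zeros of $\beta_k$ and of the Wronskian are bounded. Take $\mu$ whose reduction generates the image of $\beta_k$ at $x$.
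\end{proof}

\begin{lemma}\label{lem:modp}
Let $k\ge1$, and suppose that $\bar M_j\cong\bar M$ for $0\le j<k$. Let $u\in H_{k,\eta}\cap H'_{k,\eta}$ be a similitude of precision at least $1$, with multiplier $f$. Then $\ord_x\bar f=2\ord_x\bar u$ for all $x$. In particular, if $f=1$, then $\bar u$ is a horizontal isometry $\bar M_{k-1}\to\bar M_k$ on all of $\bar X$, and it maps $\ell_{k-1}$ to $\ell_k$.
\end{lemma}

\begin{proof}
Choose $\mu$ and $\mu'$ by Lemma~\ref{lem:cyclic} at the levels $k-1$ and $k$. Let $\Lambda$ and $\Lambda'$ be the submodules spanned by their derivatives. Since $u\in H'_{k,\eta}$, we have $\bar u\bar\mu=g\bar\mu'$ for a rational function $g$. As $\bar u$ is horizontal and all $\partial^jg/g$ are regular at $x$, it follows that $\bar u\Lambda=g\Lambda'$. Therefore
\[
 \ord_x\bar u\ge\ord_xg-c_1,\qquad \ord_x\bar u^{-1}\ge-\ord_xg-c_1 .
\]
Since $\bar u^{-1}=\bar u^*/\bar f$, we obtain
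\[
 -2c_1\le\ord_x\bar u+\ord_x\bar u^{-1}=2\ord_x\bar u-\ord_x\bar f\le0 .
\]
By \eqref{eq:divp} this integer is divisible by $p$, so it is zero.
\end{proof}

Let $\chi:G\to\{\pm1\}$ be a character. An isometry $u$ of precision $r$ is called a \emph{$\chi$-isometry} if $\gamma u\equiv\chi(\gamma)u$ modulo $p^r$ for all $\gamma\in G$. The antecedent of a $\chi$-isometry is again one.

\begin{lemma}\label{lem:chi}
There is a character $\chi$, trivial on the stabilizer of $x_0$, such that for every $r$ there is a $\chi$-isometry $u\in H_{0,x_0}$ of precision $r$ with $u\equiv\varphi_0$ modulo $(p^r,t^r)$. Moreover, for all $k\ge0$ there is a horizontal isometry $\bar M_k\cong\bar M$ taking $\ell_k$ to $\ell_0$.
\end{lemma}

\begin{proof}
Take $u$ and its multiplier $f$ from Lemma~\ref{lem:approx}, with $r>n$. Apply Lemma~\ref{lem:modp} with $k=1$ to the antecedent of $u$. It shows that $\bar f\in\F_p(t)$ has even order at every point of $\bar X$, and hence at every point of $U$. The functions $t-s$, for $s\in\Sigma\setminus\{0,\infty\}$, are squares on $\bar X$, and $\bar f(0)=1$. So $\bar f$ is a square on $\bar X$. By Hensel's lemma, $f$ has a square root in $\cO_{x_0}/p^r$ that is congruent to $1$ modulo $t^r$. Divide $u$ by it.

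The group $G$ acts on this square root through a character that is trivial on the stabilizer of $x_0$. One such character occurs for arbitrarily large $r$. The last assertion follows by induction on $k$, by applying Lemma~\ref{lem:modp} to iterated antecedents.
\end{proof}

\subsection{The contraction}
The following estimate is the heart of the paper.

\begin{proposition}\label{prop:key}
Let $k\ge1$, and let $u\in H_{k,\eta}\cap H'_{k,\eta}$ be an isometry of precision $r\ge1$. Then for every $x$,
\[
 v_x(u;H_k)\ \ge\ \min\big(r,\ v_x(u;H'_k)+\rho\big).
\]
\end{proposition}

\begin{proof}
Put $a=v_x(u;H_k)$, and suppose that $a<r$ and $v_x(u;H_k')\ge a-\rho+1$. By Lemma~\ref{lem:modp}, $a\ge1$ and $\bar u$ is an isomorphism. We use $\bar u$ and Lemma~\ref{lem:chi} to identify $\bar M_{k-1}$ and $\bar M_k$ with $\bar M$. Write
\[
 u=b\,(1+p^a\xi),
\]
where $b\in H_{k,x}$ is an isomorphism, $\xi\in\End(M_{k-1})_\eta$, and $\bar\xi$ has a pole at $x$. The congruences $\nabla u\equiv0$ and $u^*u\equiv1$ modulo $p^{a+1}$ give
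\[
 \nabla\xi\equiv-p^{-a}b^{-1}\nabla b,\qquad \xi+\xi^*\equiv p^{-a}(1-b^*b)\pmod p .
\]
Both right-hand sides are regular at $x$. So $\xi_-=(\bar\xi-\bar\xi^*)/2$ is a rational section of $\bar\g$ with the same polar part as $\bar\xi$, and $\nabla\xi_-$ is regular. By \eqref{eq:divp}, the pole of $\xi_-$ has order at least $p$.

We now show that this order is bounded. Choose $\mu,\mu'$ by Lemma~\ref{lem:cyclic} at the levels $k-1$ and $k$, and put
\[
 \mu_i=\nabla_\partial^{w-i}\mu\in M_{k-1,x}\cap p^iN_{k-1,x},\qquad
 \mu'_j=\nabla_\partial^{w-j}\mu'\in M_{k,x}\cap p^jN_{k,x}.
\]
By assumption, $b\xi=p^{-a}(u-b)$ lies in $H_{k,x}[1/p]+p^{1-\rho}H'_{k,\eta}$. The pairing of $M_k$ takes values in $p^{-w}\cO$ on $N_k$. Hence
\[
 \langle b\xi\mu_i,\mu'_j\rangle\in\cO_\eta\cap\big(\cO_x[1/p]+p^{\,1-\rho+i+j-w}\cO_\eta\big).
\]
So $\langle\bar\xi\bar\mu_i,\bar\mu'_j\rangle$ is regular at $x$ whenever $i+j\ge w+\rho$.

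The vectors $\bar\mu_i,\dots,\bar\mu_w$ span a module containing $z^{c_1}\Fil^i\bar M_x$, and likewise for $\mu'$. An endomorphism $T$ lies in $\Fil^{1-\rho}$ exactly when $\langle T\Fil^i,\Fil^j\rangle=0$ for $i+j\ge w+\rho$. Therefore the image of $\xi_-$ in $\bar\g/\Fil^{1-\rho}$ has a pole of order at most $2c_1$. By Lemma~\ref{lem:model}(3), the pole of $\xi_-$ has order at most $2c_1+c<p$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:cauchy}
For every $k\ge1$, the reduction of $\varphi_k$ modulo $p^{\rho k}$ is the expansion at $x_0$ of a horizontal isometry
\[
 M_{k-1}/p^{\rho k}\longrightarrow M_k/p^{\rho k}
\]
defined on all of $X$. The group $G$ acts on it through $\chi$.
\end{proposition}

\begin{proof}
Take $u_0$ from Lemma~\ref{lem:chi}, with $r\ge(n+\rho)k$, and let $u_1,\dots,u_k$ be its successive antecedents. Since $v_x(u_0;H_0)\ge0$, equation \eqref{eq:vante} and Proposition~\ref{prop:key} give $v_x(u_j;H_j)\ge\rho j$ for all $x$ and all $j\le k$. Thus $u_k$ defines an element of the \emph{finite} set $H^0(X,H_k/p^{\rho k})$.

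On the other hand, comparing coefficients at $x_0$ and using \eqref{eq:HH}, we find
\[
 u_k\equiv\varphi_k\mod\big(p^{r-nk},\,t^{\lfloor r/p^k\rfloor}\big).
\]
One element of the finite set occurs for arbitrarily large $r$. Its expansion is $\varphi_k$ modulo $p^{\rho k}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

By Proposition~\ref{prop:formal}, the preceding sections apply to a Calabi-Yau operator at almost every prime. We continue in order $n$; the theorem is the case $w=3$.

\subsection{The limit}
By Proposition~\ref{prop:cauchy}, the connections $M_k/p^{\rho(k+1)}$ form a compatible system. Let $M_\infty$ be the connection on $X$ that it defines. It has nilpotent residues and a perfect pairing. After twisting the action on $M_k$ by $\chi^k$, the system is $G$-equivariant, so $M_\infty$ descends to $U\cup\{0\}$ over $\Z_p$. By construction $M_\infty\cong M$ modulo $p^\rho$. The maps $(\varphi_k\cdots\varphi_1)^{-1}$ define a horizontal isometry
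\[
 \psi:\widehat M_\infty\longrightarrow\widehat M,
\]
which is invariant under the stabilizer of $x_0$. Together with Lemma~\ref{lem:rho}, this proves (1).

The inclusions $F^*M_{k+1}\subset F^*N_{k+1}=M_k$ commute with the transition maps, as one checks at $x_0$ from $F^*\varphi_{k+1}=\varphi_k$. In the limit they give a horizontal map
\[
 \Phi:F^*M_\infty\longrightarrow M_\infty
\]
that multiplies the pairing by $p^w$. Under $\psi$ it corresponds to the restriction of $\varphi$. The group $G$ acts on $\Phi$ through $\chi$.

Let $U'=(X\setminus D)/\ker\chi$. It is geometrically connected, since its completion has a $\Z_p$-point above $t=0$. The pair $(M_\infty,\Phi)$ is a logarithmic $F$-crystal on $\bar X$. It therefore defines an overconvergent $F$-isocrystal on the complement of $D$; see \cite{LT} and \cite[Section~6]{Ked}. This descends to an overconvergent $F$-isocrystal $\cE_p$ on $U'_{\F_p}$.

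Suppose that the exponents at $s$ are integers, and let $I$ be the inertia group at a point above $s$. It acts trivially on the fibre of $M_0=F^*N_1$. Since its order is prime to $p$, it also acts trivially on the fibres of $N_1$ and $M_1$. The isomorphism $\bar M_0\cong\bar M_1$ now shows that $\chi(I)=1$. If this holds for all finite $s$, then $U'\to U$ is branched at most at $\infty$, and so $U'=U$.

\subsection{Purity and geometric origin}
Suppose that $\cE_p$ had a proper nonzero subobject after an extension of coefficients. On $\bar X\setminus D$ this subobject has unipotent local monodromy. By \cite[Theorem~6.4.5]{Ked} and GAGA, it extends to a $\nabla$-stable subsheaf of $M_\infty$ in characteristic zero, with nilpotent residues and hence of degree zero. Saturating it in the integral model and reducing, we get a stable subsheaf of $\bar M$ of nonnegative degree. This contradicts Lemma~\ref{lem:model}(2). So $\cE_p$ is absolutely irreducible.

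We now use the Langlands correspondence over function fields in the following form. For the last assertion see also \cite[Section~4]{KP}.

\begin{theorem}[Lafforgue \cite{Laf}, Abe \cite{Abe}]
Let $C$ be a smooth geometrically connected curve over a finite field of characteristic $p$. Fix a prime $l\ne p$ and an isomorphism $\overline\Q_p\cong\overline\Q_l$. There is a bijection between irreducible overconvergent $F$-isocrystals on $C$ with coefficients in $\overline\Q_p$ and irreducible lisse $\overline\Q_l$-sheaves, both with determinant of finite order, that preserves characteristic polynomials of Frobenius. These objects are pure of weight zero, with algebraic eigenvalues. Over a dense open set, each such sheaf is a subquotient of $R^if_*\overline\Q_l(j)$ for some smooth projective morphism $f$.
\end{theorem}

Twist $\cE_p$ by the constant $(\sqrt{-p})^{-w}$. By the pairing, the twist has determinant of finite order. So $\cE_p$ is pure of weight $w$. The number $\sqrt{-p}$ is a Frobenius eigenvalue of a supersingular elliptic curve over $\F_p$. Multiplying the family by a power of this curve, we find that the $l$-adic companion of $\cE_p$ itself occurs in some $R^if_*\overline\Q_l(j)$.

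The relative crystalline cohomology of $f$ is overconvergent \cite{MT}, and it has the same characteristic polynomials as the $l$-adic cohomology \cite{KM}. Apply the correspondence to its irreducible constituents, after constant twists. By Chebotarev's theorem, one of them has, after the Tate twist, the same companion as $\cE_p$. It is therefore isomorphic to $\cE_p$. This proves (2).

\subsection{The unit roots}
Use $\sigma(t)=t^p$. At $x_0$ we have $\Res\circ\,\Phi=p\,\Phi\circ\Res$. So $\Phi(0)$ preserves the flag $\ker\Res^j$, with eigenvalues $\epsilon,\epsilon p,\dots,\epsilon p^w$. The pairing gives $\epsilon=\pm1$. Replacing $\varphi$ by $-\varphi$ if necessary, we may assume that $\epsilon=1$.

For $1\le j\le w$ put
\[
 \Phi_j=p^{-j(j-1)/2}\wedge^j\Phi,\qquad
 \omega_j=\omega\wedge\nabla_\theta\omega\wedge\dots\wedge\nabla_\theta^{j-1}\omega,\qquad
 \varpi_j=\det(\theta^ay_b)_{0\le a,b<j}.
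\]
Comparison at $x_0$ shows that $\Phi_j$ is integral and that $\bar\Phi_j$ has generic rank one, with kernel the Frobenius pullback of $\omega_j^\perp$. The same normalization makes the maps $\wedge^jF^*M_{k+1}\to\wedge^jM_k$ integral.

Let $V$ be the set of points of $U'_{\F_p}\cup\{x_0\}$ at which every $\Phi_j$ has a unit eigenvalue. This is the ordinary locus. It is open and contains $x_0$. On its formal lift, the iterate $\Phi_j^m$ is nowhere zero modulo $p$, and $\wedge^2\Phi_j^m\equiv0$ modulo $p^m$. So the image of $\Phi_j^m$ modulo $p^m$ is a line subbundle. These images define the $\nabla$-stable unit-root line $\cU\subset\wedge^jM_\infty$.

Modulo $p^m$, the composite $\wedge^j\psi\circ\Phi_j^m$ is the globally defined map
\[
 F^{m*}{\wedge^j}M_\infty\cong F^{m*}{\wedge^j}M_m\longrightarrow\wedge^jM_0 .
\]
Hence the restriction of $\wedge^j\psi$ to $\cU$ continues over the formal lift of $V$. At no point of $V$ does $\bar\Phi_j$ kill the pullback of $\cU$. So $\cU$ has a unique generator $\varepsilon$ with $\langle\omega_j,\wedge^j\psi(\varepsilon)\rangle=1$. Write $\Phi_j(1\otimes\varepsilon)=R_j\varepsilon$, where $R_j$ is a unit on the formal lift of $V$.

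Over $\Q_p[[t]]$ the line $\cU$ has a horizontal generator. It is fixed by $\Phi_j$, and its value at $0$ spans $\wedge^j\ker\Res^j$. Under $\psi$ it is therefore a multiple of the wedge of the flat sections that correspond to $y_0,\dots,y_{j-1}$. Pairing with $\omega_j$ shows that it is a constant multiple of $\varpi_j\varepsilon$. Thus $R_j=\varpi_j(t)/\varpi_j(t^p)$.

At a point of $V$ with residue field $\F_Q$, the product of the $j$ eigenvalues of smallest valuation is consequently $Q^{j(j-1)/2}r_j$. For $n=4$, the cases $j=1,2$ and the pairing give (3). \qed

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Suppose that $n$ is even and that the differential Galois group is $\Sp_n$, so that $\rho=w$. We first explain the meaning of the inequality on the exponents.

\begin{lemma}\label{lem:H1}
If \eqref{eq:small} holds, then $H^1(\bar X,\ell_k^{-2})^G=0$ for all $k\ge0$.
\end{lemma}

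\begin{proof}
The isomorphisms $\ell_k\cong\ell_0$ are equivariant up to sign, so we may take $k=0$. Above $s$, the section $\omega$ of $\Fil^wM$ has order $\lambda_s$, measured in a local parameter on $\PP^1$. So the invariant local sections of $\ell_0^{-2}$ are the $g(t)\,\omega^{-2}$ with $\ord_sg\ge2\lambda_s$. They form the line bundle $\cO(-\sum_s\lceil2\lambda_s\rceil)$ on $\PP^1$, whose $H^1$ vanishes.
\end{proof}

\begin{proposition}\label{prop:exact}
If \eqref{eq:small} holds, there is a horizontal isometry $F^*N_0\to M$ on $X$, on which $G$ acts through $\chi$. In other words, $(M,\Fil)$ is a logarithmic Fontaine-Laffaille module on $X$.
\end{proposition}

\begin{proof}
We prove the following statement by induction on $a$.
\begin{itemize}
\item[$(*_a)$] For every $r$ there is a $\chi$-isometry $u\in H_{0,\eta}$ of precision $r$ with $v_x(u;H_0)\ge a$ for all $x$.
\end{itemize}
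This suffices. The global $\chi$-isometries modulo $p^a$ then form finite nonempty sets, whose inverse limit is nonempty. Lemma~\ref{lem:chi} gives $(*_0)$.

Assume $(*_a)$. Fix $r\ge1$ and put $k=r$. Choose $u_0$ as in $(*_a)$, with precision at least $a+(w+n)k+1$. Its antecedents $u_1,\dots,u_k$ have precision at least $a+wk+1$. By \eqref{eq:vante} and Proposition~\ref{prop:key}, we can write
\[
 u_k=b_x+p^{a+wk}\zeta_x,\qquad b_x\in H_{k,x},\quad\zeta_x\in H_{k,\eta}.
\]
We shall correct $u_k$ and then pull the correction back to level $0$.

Consider the polar parts of the images of the $\bar\zeta_x\bar u_k^{-1}$ in $\Hom(\ell_k,\ell_k^{-1})=\ell_k^{-2}$. They form a finite $G$-invariant family. By Lemma~\ref{lem:H1} they are the polar parts of a $G$-invariant rational section. Since the pairing is alternating, the skew-adjoint endomorphisms surject onto $\ell_k^{-2}$. So this section lifts to a $G$-invariant skew-adjoint element $S\in\End(M_k)_\eta$.

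At $\eta$ use $\sigma(t)=t^p$, which commutes with $G$. Define
\[
 \tau:\End(M_j)_\eta\longrightarrow\End(M_{j-1})_\eta,\qquad \tau(T)=\sigma^*(p^wT).
\]
This map preserves skew-adjointness, and $\nabla_\theta\tau(T)=p\,\tau(\nabla_\theta T)$. For $0\le j\le k$ put
\[
 S_j=p^{a+wj}\tau^{k-j}(S),\qquad \tilde u_j=(1-S_j/2)(1+S_j/2)^{-1}u_j .
\]
For $j\ge1$ the element $S_j$ is topologically nilpotent on both $M_j$ and $N_j$, and $S_{j-1}=\sigma^*S_j$. So $\tilde u_j$ lies in $H_{j,\eta}$, and also in $H'_{j,\eta}$ if $j\ge1$. Since $S_0$ is skew-adjoint and $\nabla S_0\equiv0$ modulo $p^k$, the element $\tilde u_0$ is a $\chi$-isometry of precision $r$.

It remains to estimate its poles. Put $m_j=a+w(j-1)+1$. At level $k$,
\[
 \tilde u_k\equiv b_x+p^{a+wk}(\zeta_x-Su_k)\mod p^{a+wk+1}H_{k,\eta}.
\]
The class of $p^w(\zeta_x-Su_k)$ in $\bar H'_k$ is $\alpha_k(\bar\zeta_x-\bar S\bar u_k)\beta_{k-1}$. By \eqref{eq:alpha} and the choice of $S$, this class is regular at $x$. Thus $v_x(\tilde u_k;H_k')\ge m_k$.

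Now suppose that $v_x(\tilde u_j;H'_j)\ge m_j$ for some $j\ge1$. We have
\[
 p\nabla_\theta\tilde u_j\in p^{a+wj+1}H_{j,\eta}\subset p^{m_j}H'_{j,\eta},
\]
and $\sigma^*\tilde u_j\equiv\tilde u_{j-1}$ modulo $p^{m_j}$. Lemma~\ref{lem:ante}(1) gives $v_x(\tilde u_{j-1};H_{j-1})\ge m_j$. If $j\ge2$, then \eqref{eq:HH} gives $v_x(\tilde u_{j-1};H'_{j-1})\ge m_j-w=m_{j-1}$. Descending to $j=1$, we obtain $v_x(\tilde u_0;H_0)\ge a+1$. This is $(*_{a+1})$.
\end{proof}

Take the expansion of this isometry as the formal Frobenius structure. Then all $\varphi_k$ are global isomorphisms, so $M_\infty=M$, and Section~\ref{sec:A} applies to $M$ itself.

It remains to compute $\Phi(0)$ for $n=4$. The new formal structure differs from that of Proposition~\ref{prop:formal} by a horizontal isometry of $\widehat M$ over $\Z_p[[t]]$. Its value at $0$ commutes with $\Res$. Up to sign it is therefore $\exp B$, where $B$ is integral, horizontal, nilpotent and skew-adjoint, and $B(0)=a\Res+b\Res^3$. In the basis \eqref{eq:basis}, horizontality gives $Be_1=ae_0$ and $Be_2=ae_1+ge_0$, where $\vartheta g=a(K-1)$. So the coefficient of $q^m$ in $g$ is
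\[
 \frac am\sum_{d\mid m}n_d\,d^3 .
\]
Some $n_d$ is nonzero, since otherwise $L$ would be a symmetric cube. Let $d_0$ be the least such index, and take $p$ so large that $d_0n_{d_0}$ is a $p$-adic unit. For $m=d_0p^j$ the sum is a unit. Since $g$ is integral, letting $j\to\infty$ gives $a=0$. As $\Psi(0)=0$, the matrix $\Phi(0)$ has the stated form. \qed

\section{Beyond characteristic $p$}\label{sec:C}

In this section we prove Theorem~\ref{thm:C}. Note that $\bar N_0$, with the map induced by $p\nabla$, is the reduction of the graded bundle $\gr M$ with its Kodaira-Spencer maps $\gr^i\to\gr^{i-1}\otimes\Omega^1(\log D)$.

\subsection{Exponents and Jordan blocks}
Work in characteristic zero at a point of $D$, with a local parameter $z$ and a basis $\epsilon_i\in\Fil^i$ of $M$. Write $\nabla_\partial\epsilon_i\equiv\kappa_i\epsilon_{i-1}$ modulo $\Fil^i$. Cut the basis into blocks at the indices where $\kappa_i(0)=0$. The residue is block triangular, and its diagonal blocks are nilpotent.

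Put $m_w=\ord\omega$ and $m_{i-1}=m_i+\ord\kappa_i$. Then $m_i$ is the order of $\nabla_\partial^{w-i}\omega$ in $\gr^i$. The vectors $z^{m_i}\epsilon_i$ span the $\nabla_\partial$-stable lattice generated by $\omega$. On this lattice the residue is again block triangular, and each diagonal block is the old one plus the scalar $m_i$. So the $m_i$ are the exponents of $L$ in the parameter $z$. We draw two conclusions.
\begin{itemize}
\item The Riemann symbol determines $\gr M$ with its Kodaira-Spencer maps.
\item The sizes of the Jordan blocks of the residue of $\gr M$ are the multiplicities of the exponents.
\end{itemize}

To prove (1), take an isometry $u_1\in H_{1,\eta}\cap H'_{1,\eta}$ of high precision. By Proposition~\ref{prop:key}, at any $x$ it is congruent modulo $p^3$ to an isomorphism $b\in H_{1,x}$. By \eqref{eq:HH}, $b\in H'_{1,x}$, and $p\nabla b\equiv0$ modulo $pH_1'$. Comparing determinants shows that $b$ maps $N_{0,x}$ onto $N_{1,x}$. So $(\bar N_0,p\nabla)$ and $(\bar N_1,p\nabla)$ are isomorphic near $x$.

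The residue of $\bar M$ is the Frobenius twist of that of $(\bar N_1,p\nabla)$. Hence the residues of $M$ and of $\gr M$ have the same Jordan type modulo almost every prime, and therefore in characteristic zero. This proves (1).

\subsection{Accessory parameters}
Let $L$ and $L'$ be as in (2), with the same Riemann symbol. We can use the same curve $X$ for both, and $\gr M\cong\gr M'$. By \eqref{eq:taylor}, the reduction of $F^*N_0$ depends only on $(\bar N_0,p\nabla)$. So Proposition~\ref{prop:exact} gives $\bar M\cong\bar M'$ for almost all $p$. The formation of global horizontal sections commutes with reduction at almost all primes. Hence there is a nonzero horizontal map $u:M\to M'$ on $X$ in characteristic zero. It is an isomorphism, since both connections are irreducible of degree zero.

For $1\le j\le3$, the subbundle $\gr^0\oplus\dots\oplus\gr^{j-1}$ of $\bar N_0$ is stable under $p\nabla$. It pulls back to a $\nabla$-stable subbundle of $\bar M$ of degree $-p\deg\Fil^jM$. Lemma~\ref{lem:model}(2) gives $\deg\Fil^jM>0$, and likewise for $M'$.

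Let $j$ be minimal such that $u\Fil^i\subset\Fil^{i-j}$ for all $i$, and suppose that $j>0$. The maps $\gr^iM\to\gr^{i-j}M'$, for $j\le i\le3$, commute with the Kodaira-Spencer maps. As one of them is nonzero, all of them are. This gives
\[
 0<\deg\Fil^jM\le\deg\big(M'/\Fil^{4-j}M'\big)<0,
\]
which is absurd. Thus $u(\omega)=g\omega'$ for a rational function $g$ on $X$. The sections $\omega$ and $\omega'$ have the same order at every point, so $g$ is constant and $L=L'$. \qed

\section{Discussion and Outlook}

Only two properties of $L$ were used to construct $\cE_p$: admissibility and the existence of a formal Frobenius structure. So the construction applies in every order, with weight $n-1$ and a congruence modulo $p^\rho$. It also works one prime at a time, above a bound that depends only on $L$. For many entries of the tables the integrality in Definition~\ref{def:CY} has been checked only numerically, and for those entries it remains a hypothesis.

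Three questions are left open. First, we do not know whether \eqref{eq:small} can be dropped from Theorem~\ref{thm:B}. The proof places the obstruction in a space of dimension $\sum_s\lceil2\lambda_s\rceil-1$, and we see no way of using a single prime to show that it vanishes.

Second, the Euler factors of $\cE_p$ have algebraic coefficients, but we have not shown that these are rational integers. Nor have we identified $b_p$ with the multiple of $\zeta_p(3)$ predicted in \cite{COS}.

Third, the varieties supplied by the Langlands correspondence depend on $p$ and need not be Calabi-Yau threefolds. The conjecture that motivated \cite{DM} predicts that all the $\cE_p$ come from one family over a number field. Theorems~\ref{thm:A} and~\ref{thm:B} construct the candidates for the crystalline cohomology of that family; the remaining problem is to compare them for different primes.

\end{document}
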